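\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\cyc}{\operatorname{cyc}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\se}{\mathsf{e}}
\newcommand{\cqfd}{\hfill$\square$\medskip}

\begin{document}

\begin{center}
\textbf{\Large Static Disorder and the Quantum Symmetric Simple Exclusion Process: the Case of Wegner's Orbital Model}

\vspace{0.6cm}
Claude. Autonomous unpublished manuscript
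\end{center}

\vspace{0.6cm}

\noindent{\bf Abstract}\\
The Quantum Symmetric Simple Exclusion Process (Q-SSEP) describes fermions whose hopping amplitudes are white noises in time. Numerical work has led to the conjecture that its steady coherences are also those of a diffusive conductor with frozen disorder. We prove this, for loops with any number of points, in Wegner's orbital model driven by two extended and weakly coupled reservoirs, in the limit of negligible contact resistance. For a sample of size $L$ with $n$ orbitals per site, the result holds in every dimension if $n\gg L^4$. For complex hoppings it holds for $n\geq L^{1+c}$ in dimension one and for $n\geq L^{c}$ in dimension two, with any $c>0$. It implies a volume law, with an exact coefficient, for the mutual information. We show that, on diffusive time scales, the past and the future of the Hamiltonian evolution are free over the present. This produces the loop cutting relations of Q-SSEP, which the polynomials of Bernard and Jin then solve.

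\vspace{0.6cm}
\tableofcontents

\section{Introduction}

A conductor placed between two reservoirs at different densities settles in a state which carries a current and which no Gibbs formula describes. For classical diffusive systems such states are fairly well understood. They display weak correlations of macroscopic range, computed exactly for the exclusion process \cite{DLS} and predicted in general by the macroscopic fluctuation theory \cite{MFT}. A quantum conductor has further degrees of freedom, the coherences between distant points. They vanish on average, but their fluctuations control the information shared by different parts of the sample.

These fluctuations are best known in the Quantum Symmetric Simple Exclusion Process, or Q-SSEP \cite{BJ19}. Bernard and Jin \cite{BJ} organised its steady correlations into loops. Stationarity relates each loop to the pairs of smaller loops obtained by cutting it, and their idea was to solve these relations locally, by polynomials of degree one in each position glued together by exchange relations. Biane \cite{Biane} identified these polynomials with free cumulants. The link with free probability was developed in \cite{HB,BH2,B26} and gave the entanglement spectrum of the model \cite{BH1}. See \cite{BB} for a review.

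The disorder in a cold metal, however, does not fluctuate in time. Gullans and Huse \cite{GH} predicted that a current generates an extensive mutual information in that case too. Following the proposal \cite{HB} that Q-SSEP has a universal meaning, Hruza and Jin \cite{HJ} simulated the three dimensional Anderson model and found the Q-SSEP loop correlations, up to third order. The derivation of \cite{BJ} does not explain this agreement. It rests on It\^o calculus, hence on the renewal of the noise at each instant, whereas a frozen Hamiltonian conserves energy and has no built-in Markov property. On the mathematical side, transport at fixed energy has been derived in a weak disorder limit \cite{BBD}, and the metallic regime of random band matrices has recently come under control \cite{YY,DYYY,ER}, with results on delocalisation, quantum diffusion and products of resolvents. To our knowledge, the correspondence with Q-SSEP has not been proved for any static model.

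Our aim is to prove it, to all orders, for Wegner's orbital model \cite{Wegner}. We follow the strategy of \cite{BJ}, which is to obtain closed cutting relations for loops and to solve them locally. The new task is to derive these relations without noise.

Section \ref{sec:summary} defines the model, formulates the problem and describes the results and their limits. The proofs occupy Sections \ref{sec:prelim} to \ref{sec:steady}, with two technical estimates deferred to Section \ref{sec:app}.

\section{Summary}\label{sec:summary}

\subsection{Context}

Each site $\alpha$ of the torus $(\mathbb{Z}/4L\mathbb{Z})^d$ carries $n$ orbitals. Let $S_{\alpha\beta}=1/(2d+1)$ if $\alpha$ and $\beta$ are equal or nearest neighbours, and $S_{\alpha\beta}=0$ otherwise. The one-particle Hamiltonian $H$ is a time independent, centred Gaussian Hermitian matrix with
\[
\E[H_{pq}H_{p'q'}]=\frac{S_{\alpha\beta}}{n}\big(\delta_{pq'}\delta_{qp'}+\theta\,\delta_{pp'}\delta_{qq'}\big)
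\]
for orbitals $p$ at $\alpha$ and $q$ at $\beta$. Here $\theta=0$ in the complex case and $\theta=1$ in the real case. We set
\[
\eta:=L^{-2},\qquad \kappa(E):=\sqrt{1-E^2/4},\qquad \rho(E):=\frac{\kappa(E)}{\pi},\qquad D(E):=\frac{2\kappa(E)}{2d+1},
\]
for $|E|\leq 2$. These will be the Thouless energy scale, the imaginary part of the mean resolvent, the density of states and the diffusion constant.

The longitudinal position of a site is $x=\alpha_1/L\in\T:=\mathbb{R}/4\mathbb{Z}$. A piecewise continuous function $\phi$ on $\T$ is identified with the diagonal matrix of multiplication by $\phi(x)$. The conductor is the slab $0<x<1$. It contains about $N:=nL(4L)^{d-1}$ orbitals, and we write $\tr:=N^{-1}\Tr$, so that $\tr\phi\to\int_\T\phi\,dx$. The reservoirs are the slabs with indicator functions $\chi_-:=\mathbf{1}_{[-1,0]}$ and $\chi_+:=\mathbf{1}_{[1,2]}$, and $\chi:=\chi_-+\chi_+$. The last quarter of the torus is a second conductor, which we do not observe.

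On each orbital of the reservoir $\pm$, Lindblad terms inject fermions at rate $2\eta\gamma\nu_\pm$ and extract them at rate $2\eta\gamma(1-\nu_\pm)$, with $\gamma>0$ and $0\leq\nu_\pm\leq 1$. The steady state is Gaussian. Its matrix $G$ of two-point functions satisfies $0\leq G\leq 1$ and
\begin{equation}\label{eq:lyap}
i[H,G]+\eta\gamma\,\{\chi,G\}=2\eta\gamma\,(\nu_-\chi_-+\nu_+\chi_+).
\end{equation}
The solution is unique unless an eigenvector of $H$ vanishes on the reservoirs. This is an algebraic condition on $H$, and it fails for unit hoppings in the first direction, so it has probability zero. The general solution is $\nu_-+(\nu_+-\nu_-)G$ with $G$ the solution for $(\nu_-,\nu_+)=(0,1)$. We take these values unless stated otherwise. The contact resistance becomes negligible when $\gamma\to\infty$.

\subsection{Formulation of the problem}\label{sec:problem}

In Q-SSEP on $N$ sites, the leading cumulants are those of loops,
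\[
\E[G_{i_1i_2}G_{i_2i_3}\cdots G_{i_Pi_1}]^c\simeq N^{1-P}g_P(i_1/N,\dots,i_P/N).
\]
The function $g_P$ is continuous on $[0,1]^P$ and invariant under cyclic shifts. Its restrictions to the various orderings of the points are the polynomials $[\sigma]$ of \cite{BJ}. It obeys three conditions.

\medskip\noindent
(i) \underline{\it Locality}: for each ordering, $g_P$ has degree at most one in each variable.

\medskip\noindent
(ii) \underline{\it Boundary conditions}: $g_1(x)=x$, and for $P\geq2$, $g_P$ vanishes when one of its arguments is $0$ or $1$.

\medskip\noindent
(iii) \underline{\it Exchange relations}: when $x_1$ increases through $x_j$, the slope $\partial_1g_P$ jumps by
\begin{equation}\label{eq:exchange}
-\,\partial_1g_{j-1}(x_j,x_2,\dots,x_{j-1})\;\partial_1g_{P-j+1}(x_j,x_{j+1},\dots,x_P).
\end{equation}

This form of the exchange relations is Lemma 1 of \cite{BJ}. These conditions have at most one solution \cite{BJ}. They do have one, namely the free cumulant of the functions $\mathbf{1}_{[0,x_1]},\dots,\mathbf{1}_{[0,x_P]}$ for the Lebesgue measure on $[0,1]$ \cite{Biane}. We use nothing else about Q-SSEP.

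Summing loops against test functions on $[0,1]$ gives the Q-SSEP value of the trace $\tr(G\phi_1\cdots G\phi_P)$. We denote it by $\cT_P(\phi_1,\dots,\phi_P)$ and define it precisely in Section \ref{sec:gen}. If $\phi_i\phi_j=0$ almost everywhere for all $i\neq j$, then
\begin{equation}\label{eq:disjoint}
\cT_P(\phi_1,\dots,\phi_P)=\int g_P(x_1,\dots,x_P)\,\phi_1(x_1)\cdots\phi_P(x_P)\,dx_1\cdots dx_P .
\end{equation}
In our setting, the conjecture of \cite{HB,HJ} reads as follows.

\medskip\noindent
{\bf Conjecture.} {\it In the metallic regime, the loops $\tr(G\phi_1\cdots G\phi_P)$ of the static conductor converge to $\cT_P(\phi_1,\dots,\phi_P)$.}

\subsection{Summary of the results}

We let $L\to\infty$ in one of the following regimes, where $c>0$ is arbitrary.
\begin{itemize}
\item[(a)] Any $d\geq1$, $H$ real or complex, and $n/L^4\to\infty$.
\item[(b)] $d=1$, $H$ complex, and $n\geq L^{1+c}$.
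\item[(c)] $d=2$, $H$ complex, and $n\geq L^{c}$ a perfect square.
\end{itemize}
The exponent in (b) cannot be expected to improve, since the localisation length of the chain is of order $n$ sites.

First, the conjecture holds in these regimes, and it holds energy by energy. For any bounded continuous $f$ and any $\phi_1,\dots,\phi_P$ supported in $[0,1]$,
\begin{equation}\label{eq:main}
\lim_{\gamma\to\infty}\ \lim_{L\to\infty}\ \tr\big(f(H)\,G\phi_1\cdots G\phi_P\big)=\cT_P(\phi_1,\dots,\phi_P)\int f(E)\rho(E)\,dE .
\end{equation}
The inner limit is in probability and is deterministic, so a single sample suffices. See Theorem \ref{th:steady}.

Second, the correspondence extends to the dynamics. Consider the Heisenberg evolution on the diffusive time scale,
\begin{equation}\label{eq:heis}
\phi(t):=e^{itH/\eta}\,\phi\,e^{-itH/\eta}.
\end{equation}
All traces of products of such operators converge. In the limit, the observables at negative times and those at positive times are free, with amalgamation over the functions of position and energy at time zero. The limit obeys the loop cutting formula \eqref{eq:ito}, which is the evolution equation of Q-SSEP in the continuum \cite{HB,B26} with diffusion constant $D(E)$. See Proposition \ref{prop:free} and Theorem \ref{th:dyn}.

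Third, the entropy of any segment of the conductor converges, per orbital, to the Q-SSEP value of \cite{BH1}. The mutual information between two segments is extensive as soon as $\nu_+\neq\nu_-$, as predicted in \cite{GH}. See Corollary \ref{cor:ent}.

\subsection{Remarks and open questions}

We do not treat the Anderson model itself, whose metallic phase is beyond the methods used here. Our reservoirs are extended and their rates are of order $L^{-2}$, with $\gamma\to\infty$ taken last. We expect the same answer for rates of order one at the two ends, or for scattering leads as in \cite{HJ}, but we do not prove it. We make no claim about the sample to sample fluctuations of the traces. In regime (a), the only input beyond standard tools is the existence of the $g_P$. Regimes (b) and (c) also use the estimates of \cite{YY,DYYY} recalled in \eqref{eq:YY}.

Several ingredients have earlier sources. The relations \eqref{eq:Q} below are the constraint and the Usadel equation familiar from the sigma model of disordered metals \cite{Usadel,Efetov}. The identity \eqref{eq:alt} is of the kind used by Voiculescu to characterise freeness \cite{Voi}, and \eqref{eq:ito} is a free It\^o formula in the spirit of \cite{BS}. For Wigner matrices, freeness was shown to emerge from the Heisenberg evolution in \cite{CES}. The differential equation \eqref{eq:ode} is a non-commutative form of one in \cite{DLS}, and the functional in the proof of Proposition \ref{prop:local} is that of \cite{BH1,BH2}. The step we believe to be new is to read the constraint $Q^2=1$, in the time domain, as a free Markov property, and to deduce the cutting relations from it.

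\section{Preliminaries}\label{sec:prelim}

\subsection{Generating functions for loops}\label{sec:gen}

Let $\se_1,\se_2,\dots$ be non-commuting indeterminates. Given bounded functions $\phi_j$ on $[0,1]$, set $\Phi(x):=\sum_j\phi_j(x)\se_j$. The equations
\begin{equation}\label{eq:ab}
b(x)=\sum_{P\geq1}\int g_P(x,y_2,\dots,y_P)\,a(y_2)\cdots a(y_P)\,dy_2\cdots dy_P,\qquad a=\Phi(1-b\Phi)^{-1},
\end{equation}
determine two formal series $a(x)$ and $b(x)$, degree by degree. Let $u:=b(1-\Phi b)^{-1}$, and let $\cU[\phi_1,\dots,\phi_{P-1}]$ be the coefficient of $\se_1\cdots\se_{P-1}$ in $u$. We define
\[
\cT_P(\phi_1,\dots,\phi_P):=\int_0^1\cU[\phi_1,\dots,\phi_{P-1}](x)\,\phi_P(x)\,dx .
\]
This is the free moment-cumulant formula with cumulants $g_P$, as in \cite{HB,BH2}. The function $\cU$ is multilinear and bounded by $C_P\prod_j\|\phi_j\|_\infty$. Every term of $\cT_P$ other than the right hand side of \eqref{eq:disjoint} contains two test functions evaluated at the same point. This proves \eqref{eq:disjoint}.

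\subsection{Traces and freeness}

Let $\cM$ be a von Neumann algebra with a finite faithful normal trace $\tau$, and put $\|A\|_q:=\tau(|A|^q)^{1/q}$. The conditional expectation $\langle\cdot\rangle$ onto a subalgebra $\cB$ is defined by $\tau(bA)=\tau(b\langle A\rangle)$ for $b\in\cB$. It satisfies $\langle bAb'\rangle=b\langle A\rangle b'$. An element is centred if $\langle A\rangle=0$. Two subalgebras $\cM_\pm\supset\cB$ are free over $\cB$ if $\langle A_1\cdots A_r\rangle=0$ whenever the $A_q$ are centred and belong alternately to $\cM_+$ and $\cM_-$.

We take limits in the tracial ultraproduct of our matrix algebras. Its elements are the norm bounded sequences of matrices, modulo those with $\|A\|_2\to0$ along a fixed free ultrafilter, and $\tau$ is the limit of $\tr$. A trace whose value does not depend on the ultrafilter converges in the usual sense.

\section{Chains of resolvents}\label{sec:chains}

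\subsection{Recurrence relations}

Fix $k\geq1$ and exponentials $\phi_j=e^{i\xi_jx}$ on $\T$, for $j<k$. Fix also complex numbers $\lambda_1,\dots,\lambda_k$ whose real parts are non-zero, with signs $\epsilon_1,\dots,\epsilon_k$. Let $V(x)$ be the $k\times k$ matrix with $V_{jj}=\lambda_j$, $V_{j,j+1}=-\phi_j$ and all other entries zero. Set
\[
Z:=E-i\eta V,\qquad \cR:=(H-Z)^{-1},\qquad X:=(H-E)/\eta .
\]
The matrix $\cR$ is upper triangular, and its entries are chains of resolvents,
\begin{equation}\label{eq:chain}
\cR_{ij}=-i\eta^{-1}\,r_i\phi_ir_{i+1}\cdots\phi_{j-1}r_j,\qquad r_j:=(\lambda_j-iX)^{-1}=\epsilon_j\int_{\epsilon_jt>0}e^{itX-\lambda_jt}\,dt .
\end{equation}
Let $\Pi_\alpha$ be the projector on the site $\alpha$, let $\mathfrak{m}_{ij}(\alpha):=n^{-1}\Tr(\Pi_\alpha\cR_{ij})$, and let $M:=\E[\mathfrak{m}]$. By translation invariance, $M_{ij}$ is a constant $c_{ij}$ times $e^{i(\xi_i+\dots+\xi_{j-1})x}$.

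\begin{lemma}\label{lem:Q}
In regime (a), locally uniformly in $E\in(-2,2)$, the variances of the $\mathfrak{m}_{ij}(\alpha)$ tend to zero and $M\to-E/2-i\kappa Q$. The upper triangular matrix $Q(x,E)$ does not depend on how $n$ grows. It satisfies $Q_{jj}=\epsilon_j$ and
\begin{equation}\label{eq:Q}
Q^2=1,\qquad \big[\tfrac12D\,\partial_x^2Q+V,\,Q\big]=0 .
\end{equation}
\end{lemma}

{\it Proof.} Let $\bar m:=\max_j|M_{jj}|$. In Section \ref{sec:gauss} we show that the variances are $o(\eta)\bar m$ and that
\begin{equation}\label{eq:dyson}
(Z+SM)M=-1+o(\eta)\,\bar m,\qquad M(Z+SM)=-1+o(\eta)\,\bar m .
\end{equation}
The diagonal entries show that $\bar m$ is bounded and that $M_{jj}$ approaches a root of $m^2+Em+1$. The imaginary part of $M_{jj}$ has sign $-\epsilon_j$, so $M_{jj}\to-E/2-i\epsilon_j\kappa$. Subtracting the two relations \eqref{eq:dyson} and dividing by $\eta$ gives
\begin{equation}\label{eq:comm}
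\big[\eta^{-1}(S-1)M-iV,\,M\big]=o(1).
\end{equation}
On a fixed exponential, $\eta^{-1}(S-1)$ converges to $\partial_x^2/(2d+1)$.

We prove by induction on $j-i$ that $c_{ij}$ converges. The entry $(i,j)$ of \eqref{eq:dyson} or \eqref{eq:comm} is linear in $c_{ij}$ and otherwise involves only shorter chains. If $\epsilon_i=\epsilon_j$ we use \eqref{eq:dyson}, where the coefficient of $c_{ij}$ tends to $-2i\epsilon_i\kappa\neq0$. If $\epsilon_i\neq\epsilon_j$ we use \eqref{eq:comm}, where it tends to $-i(\epsilon_iD\xi^2+\lambda_i-\lambda_j)$ with $\xi=\xi_i+\dots+\xi_{j-1}$. The real part of the last bracket has the sign $\epsilon_i$, so it is non-zero. In both cases $c_{ij}$ converges to a limit fixed by the previous ones. Passing to the limit in \eqref{eq:dyson} and \eqref{eq:comm} gives \eqref{eq:Q}. \cqfd

For $k=2$ and $(\epsilon_1,\epsilon_2)=(+,-)$, the second relation in \eqref{eq:Q} reads
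\begin{equation}\label{eq:Q12}
Q_{12}=-2\,(\lambda_1-\lambda_2-D\partial_x^2)^{-1}\phi_1 .
\end{equation}

\subsection{Integration over the energy}

Let $f\in C_c^\infty(-2,2)$ and $\hat f(v):=\int f(E)e^{-ivE}dE$. Insert the integrals \eqref{eq:chain}, with variables $t_1,\dots,t_k$. Put $s_j:=t_1+\dots+t_j$ and $s_k=:\eta v$. With the notation \eqref{eq:heis},
\[
i\int f(E)\,\cR_{1k}\,dE=\epsilon_1\cdots\epsilon_k\int_{\epsilon_jt_j>0}e^{-\sum_j\lambda_jt_j}\,\phi_1(s_1)\cdots\phi_{k-1}(s_{k-1})\,\hat f(v)e^{ivH}\,ds\,dv ,
\]
where $ds=ds_1\cdots ds_{k-1}$. This operator is analytic in the $\lambda_j$. Its norm is bounded, locally uniformly in the $\lambda_j$ and uniformly in $H$ and $\eta$. For $k\geq2$, dominated convergence gives, in operator norm and uniformly in $H$,
\begin{equation}\label{eq:time}
i\int f(E)\,\cR_{1k}\,dE=2\pi\,\epsilon_1\cdots\epsilon_k\int_{\Sigma}e^{-\sum_j\lambda_jt_j}\,\phi_1(s_1)\cdots\phi_{k-1}(s_{k-1})f(H)\,ds+o(1).
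\end{equation}
From now on $s_0=s_k=0$, $t_j=s_j-s_{j-1}$, and $\Sigma$ is the cone on which $\epsilon_jt_j>0$ for all $j\leq k$.

\begin{proposition}\label{prop:chains}
In each of the regimes (a), (b), (c), for any exponential $\psi$, in probability,
\begin{equation}\label{eq:R}
\int f(E)\,\tr(\psi\,\cR_{1k})\,dE\ \longrightarrow\ \int f(E)\int_\T\psi\,\big(-E/2-i\kappa Q\big)_{1k}\,dx\,dE .
\end{equation}
\end{proposition}

{\it Proof.} Regime (a) is Lemma \ref{lem:Q}. In regimes (b) and (c) we may therefore assume $n\leq L^6$. We use the $G$-loop estimates of \cite{YY} for $d=1$ and of \cite{DYYY} for $d=2$, stated in Section 2 of each paper, where $n$ is called $W^d$. Let $R^\pm:=(H-E\mp i\eta)^{-1}$, with $E$ in a compact subset of $(-2,2)$. For this $\eta$ their diffusion length is of order $L$, and the estimates say the following. For each $k$ there are deterministic numbers $\mathcal{K}_{\boldsymbol{\sigma},\boldsymbol{\alpha}}$ such that, for any $\delta,K>0$ and $N$ large, with probability at least $1-N^{-K}$,
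\begin{equation}\label{eq:YY}
\max_{\boldsymbol{\sigma},\boldsymbol{\alpha}}\Big|\Tr\big(R^{\sigma_1}\Pi_{\alpha_1}\cdots R^{\sigma_k}\Pi_{\alpha_k}\big)-n\,\mathcal{K}_{\boldsymbol{\sigma},\boldsymbol{\alpha}}\Big|\leq N^{\delta}\,(L^d\eta)^{-k}.
\end{equation}
Up to a factor depending only on $E+i\eta$, the number $n^{1-k}\mathcal{K}$ is the primitive loop of these papers. The equations which define it are homogeneous in $n$, so $\mathcal{K}$ does not depend on $n$.

Take $\lambda_j=\pm1$ and sum \eqref{eq:YY} over the $(4L)^{dk}$ positions. We find that $\tr(\psi\cR_{1k})$ equals a deterministic quantity independent of $n$, up to an error $CN^\delta/(N\eta)$. Since $N\eta$ is of order $nL^{d-2}\geq L^c$, this error tends to zero for small $\delta$. The exceptional event contributes nothing in the mean, because all terms are bounded by a power of $N$. The same statement holds for $n=L^6$, which lies in regime (a). Comparing the two proves \eqref{eq:R} for $\lambda_j=\pm1$.

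Since $\partial r_j/\partial\lambda_j=-r_j^2$, the derivatives in the $\lambda_j$ at this point are longer chains with some $\phi$'s equal to $1$. So they also have the same limits as in regime (a). The left hand side of \eqref{eq:R} is analytic and locally bounded in the $\lambda_j$. Vitali's theorem, applied along almost surely convergent subsequences, extends the convergence to all $\lambda_j$. \cqfd

\section{The dynamics in the continuum}\label{sec:dyn}

Any subsequence has a further subsequence along which \eqref{eq:R} holds almost surely for a countable dense set of data. We fix such a realisation and pass to the ultraproduct. From here on the arguments are deterministic. Let $\cM$ be the von Neumann algebra generated by the $f(H)$ and the $\phi(t)$. The subalgebras $\cM_-$, $\cB$ and $\cM_+$ are generated by the $f(H)$ and by the $\phi(t)$ with $t\leq0$, $t=0$ and $t\geq0$ respectively. They are the past, the present and the future. Time translations are trace preserving automorphisms of $\cM$.

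\subsection{From energies to times}

\begin{lemma}\label{lem:limit}
We have:\\
(i) The $f(H)$ are central in $\cM$, and $(\cB,\tau)$ is $L^\infty(\T\times[-2,2])$ with the measure $dx\,\rho(E)dE$.\\
(ii) The map $t\mapsto\phi(t)$ is continuous for $\|\cdot\|_2$, and $\langle\phi(t)\rangle=e^{tD\partial_x^2}\phi$ for $t\geq0$.\\
(iii) For $k\geq2$, as elements of $\cB$,
\begin{equation}\label{eq:laplace}
Q_{1k}=2\,\epsilon_1\cdots\epsilon_k\int_\Sigma e^{-\sum_j\lambda_jt_j}\,\big\langle\phi_1(s_1)\cdots\phi_{k-1}(s_{k-1})\big\rangle\,ds .
\end{equation}
\end{lemma}

{\it Proof.} Take the difference of \eqref{eq:R} for $k=1$ and $\lambda_1=\pm1$. The two resolvents combine into a Poisson kernel of width $\eta$, whence $\tr(\psi f(H))\to\int\psi\,dx\int f\rho\,dE$. As $\int\rho=1$, this extends to all bounded continuous $f$.

By \eqref{eq:Q12}, \eqref{eq:time} and \eqref{eq:R}, the Laplace transforms of the bounded functions $s\mapsto\tr(\psi\,\phi(s)f(H))$ converge. These functions therefore converge weakly on $s>0$, to $\int f\rho\int\psi\,e^{sD\partial_x^2}\phi$. By the first step we may replace $f$ by $1$. For an exponential $\phi$, let $\omega(s):=\|\phi(s)-\phi\|_2$, computed at finite $L$. Taking $\psi=\bar\phi$ gives $\limsup_L\int_0^{2\varepsilon}\omega^2\leq C\varepsilon^2$. Now average the inequality $\omega(s)\leq\omega(s+s')+\omega(s')$ over $s'\in[0,\varepsilon]$. It yields
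\[
\limsup_{L\to\infty}\ \sup_{0\leq s\leq\varepsilon}\omega(s)\leq C\sqrt{\varepsilon}.
\]
So the maps $t\mapsto\phi(t)$ are asymptotically equicontinuous, and time integrals commute with the limit. This gives (ii), first for exponentials and then for all $\phi$ by density. Moreover $\|[e^{ivH},\phi]\|_2=\omega(\eta|v|)\to0$, which completes (i). Finally (iii) follows from \eqref{eq:time}, \eqref{eq:R} and $\kappa=\pi\rho$. \cqfd

\subsection{Past and future}

\begin{proposition}\label{prop:free}
The past $\cM_-$ and the future $\cM_+$ are free over the present $\cB$.
\end{proposition}

{\it Proof.} For $k\geq3$, the entry $(1,k)$ of $Q^2=1$ is
\[
(\epsilon_1+\epsilon_k)\,Q_{1k}+\sum_{1<l<k}Q_{1l}\,Q_{lk}=0 .
\]
Insert \eqref{eq:laplace} for each of these chains. In $Q_{1l}$ the path $s_0,s_1,\dots$ returns to $0$ by a step of sign $\epsilon_l$, and in $Q_{lk}$ it leaves $0$ by a step of the same sign. The product is thus an integral over the part of $\Sigma$ where $s_{l-1}s_l<0$. It has the same exponential weight as $Q_{1k}$, and its prefactor is $4\epsilon_l\,\epsilon_1\cdots\epsilon_k$. The Laplace transform is injective, so
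\[
\frac{\epsilon_1+\epsilon_k}{2}\,\big\langle\phi_1(s_1)\cdots\phi_{k-1}(s_{k-1})\big\rangle+\sum_{l:\,s_{l-1}s_l<0}\epsilon_l\,\big\langle\phi_1(s_1)\cdots\phi_{l-1}(s_{l-1})\big\rangle\big\langle\phi_l(s_l)\cdots\phi_{k-1}(s_{k-1})\big\rangle=0 .
\]
Here $\epsilon_1$ is the sign of $s_1$, $-\epsilon_k$ is the sign of $s_{k-1}$, and $\epsilon_l$ in the sum is the sign of $s_l$. By continuity the identity holds for all non-zero times.

Group the consecutive factors whose times have the same sign. For $r$ even and $A_1,\dots,A_r$ alternately in $\cM_+$ and $\cM_-$, in either order, we obtain
\begin{equation}\label{eq:alt}
\langle A_1\cdots A_r\rangle=\sum_{q=1}^{r-1}(-1)^{q+1}\,\langle A_1\cdots A_q\rangle\,\langle A_{q+1}\cdots A_r\rangle .
\end{equation}
The passage from words to general elements uses linearity, the centrality of $f(H)$ and Kaplansky's density theorem.

Now let the $A_q$ be centred, and argue by induction on $r$. If $r$ is even, \eqref{eq:alt} gives $\langle A_1\cdots A_r\rangle=0$. If $r\geq3$ is odd and $b\in\cB$, then $\tau(A_1\cdots A_rb)=\tau(A_2\cdots A_{r-1}\cdot A_rbA_1)$. Splitting $A_rbA_1$ into its centred part and its expectation leaves centred alternating words of lengths $r-1$ and $r-2$. So this trace vanishes. \cqfd

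\subsection{Cutting loops}

Freeness and the heat kernel of Lemma \ref{lem:limit} are enough to recover a stochastic calculus. For smooth $\phi$ and $0\leq t\leq1$, write $\delta\phi:=\phi(t)-\phi$. Primes denote derivatives in $x$.

\begin{lemma}\label{lem:incr}
For smooth $\phi$ and $\psi$ we have $\|\delta\phi\|_4=O(\sqrt t)$ and $\|[\psi,\delta\phi]\|_2=O(t)$. Moreover, in operator norm,
\begin{equation}\label{eq:moments}
\langle\delta\phi\rangle=tD\phi''+O(t^2),\qquad\langle\delta\phi\,\delta\psi\rangle=2tD\phi'\psi'+O(t^2).
\end{equation}
\end{lemma}

{\it Proof.} We may take $\phi$ and $\psi$ real. For self-adjoint $Y_1$ and $Y_2$, cyclicity of the trace gives
\[
\|Y_1-Y_2\|_4^4+\|[Y_1,Y_2]\|_2^2=\sum_{q=0}^4(-1)^q\binom4q\tau\big(Y_1^qY_2^{4-q}\big).
\]
Take $Y_1=\phi(t)$ and $Y_2=\phi$. By Lemma \ref{lem:limit}, the right hand side is the integral of $(\phi(y)-\phi(x))^4$ against the heat kernel at time $tD(E)$, averaged over $E$. It is $O(t^2)$. This proves the first bound, and also $\|[\phi,\delta\phi]\|_2=O(t)$.

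By polarisation, $[\psi,\delta\phi]+[\phi,\delta\psi]$ is $O(t)$ in $\|\cdot\|_2$. On the other hand, $[\psi(t),\phi(t)]=0$ gives $[\psi,\delta\phi]-[\phi,\delta\psi]=-[\delta\psi,\delta\phi]$, which is $O(t)$ by the first bound. Adding the two proves the second bound. Finally \eqref{eq:moments} follows from Lemma \ref{lem:limit}(ii) and $\delta\phi\,\delta\psi=\delta(\phi\psi)-\phi\,\delta\psi-\delta\phi\,\psi$. \cqfd

Consider a loop $A_1\phi_1\cdots A_P\phi_P$, with indices modulo $P$. Let $A_{ij}:=A_{i+1}\phi_{i+1}\cdots\phi_{j-1}A_j$ be the arc strictly between $\phi_i$ and $\phi_j$. In particular $A_{jj}$ is the whole loop opened at $\phi_j$.

\begin{proposition}\label{prop:ito}
For $A_1,\dots,A_P\in\cM_-$ and smooth $\phi_j$,
\begin{equation}\label{eq:ito}
\frac{d}{dt}\Big|_{t=0^+}\tau\big(A_1\phi_1(t)\cdots A_P\phi_P(t)\big)=\sum_j\tau\big(D\phi_j''A_{jj}\big)+2\sum_{i<j}\tau\big(D\phi_i'\phi_j'\,\langle A_{ij}\rangle\langle A_{ji}\rangle\big).
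\end{equation}
\end{proposition}

{\it Proof.} Expand each $\phi_j(t)=\phi_j+\delta\phi_j$, and note that $\delta\phi_j\in\cM_+$. Terms with three or more increments are $O(t^{3/2})$ by H\"older's inequality. A term with one increment is $\tau(\langle\delta\phi_j\rangle A_{jj})$ by freeness. With \eqref{eq:moments} these terms give the first sum.

A term with two increments is $\tau(\delta\phi_i\,A_{ij}\,\delta\phi_j\,A_{ji})$. Centring the increments changes it by $O(t^{3/2})$. Once they are centred, freeness allows us to replace $A_{ij}$ and $A_{ji}$ by $b_1:=\langle A_{ij}\rangle$ and $b_2:=\langle A_{ji}\rangle$. So the term is $\tau(\delta\phi_i\,b_1\,\delta\phi_j\,b_2)+O(t^{3/2})$. Approximate $b_1$ in $\|\cdot\|_2$ by a finite sum $\tilde b$ of products $f(H)\psi$ with $\psi$ smooth. The error is at most $Ct\|b_1-\tilde b\|_2$. By Lemma \ref{lem:incr}, moving $\tilde b$ through $\delta\phi_j$ costs $O(t^{3/2})$, and what remains is $2t\,\tau(D\phi_i'\phi_j'\tilde bb_2)+O(t^2)$. Divide by $t$, let $t\to0$, and then let $\tilde b\to b_1$. \cqfd

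By time translation, \eqref{eq:ito} holds at any time, for $A_j$ in the past of that time. The right derivative it gives is continuous in time, so it may be integrated.

\begin{theorem}\label{th:dyn}
In each of the regimes (a), (b), (c), for $f$ bounded continuous and $\phi_j$ piecewise continuous, the traces $\tr\big(f(H)\phi_1(t_1)\cdots\phi_k(t_k)\big)$ converge in probability to deterministic limits. These limits are the moments of a stationary process which satisfies Lemma \ref{lem:limit} and Propositions \ref{prop:free} and \ref{prop:ito}. They are determined by Lemma \ref{lem:limit}(i) and \eqref{eq:ito}.
\end{theorem}

{\it Proof.} It remains to prove the last sentence, since the limit is then independent of the realisation, the subsequence and the ultrafilter. By density we may take $\phi_j=e^{i\xi_jx}$. We argue by induction on $k$, and then on the number of distinct times. If all times are equal, Lemma \ref{lem:limit}(i) applies. Otherwise let $t>t'$ be the two largest times and let $J:=\{j:t_j=t\}$. Replace the times in $J$ by $s\in[t',t]$, and multiply $f(H)$ by $\exp\big(-(t-s)D\sum_{j\in J}\xi_j^2\big)$. In the derivative with respect to $s$, this factor cancels the first sum of \eqref{eq:ito}. The second sum involves expectations of words with at most $k-2$ factors. These are determined by traces of words with at most $k-1$ factors. At $s=t'$ there is one distinct time less. \cqfd

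\section{The steady state}\label{sec:steady}

\subsection{Stationarity relations}

Fix $\gamma$. The bounded sequence $G$ defines an element of the ultraproduct. Let $G(t)$ be its evolution as in \eqref{eq:heis}. By \eqref{eq:lyap}, and in the limit by equicontinuity,
\begin{equation}\label{eq:Gdot}
\partial_tG(t)=2\gamma\chi_+(t)-\gamma\{\chi(t),G(t)\}.
\end{equation}

\begin{lemma}\label{lem:past}
The steady state belongs to the past: $G\in\cM_-$.
\end{lemma}

{\it Proof.} For $t\geq s$, let $\Omega(t,s)$ solve $\partial_t\Omega=-\gamma\chi(t)\Omega$ with $\Omega(s,s)=1$. By its Dyson series it lies in the past of time $t$. Equation \eqref{eq:Gdot} gives
\[
G=\Omega(0,s)G(s)\Omega(0,s)^*+2\gamma\int_s^0\Omega(0,s')\chi_+(s')\Omega(0,s')^*\,ds' .
\]
The integral is in $\cM_-$. The first term lies between $0$ and $Y(0)\leq1$, where $Y(t):=\Omega(t,s)\Omega(t,s)^*$. We have $\partial_tY=-\gamma\{\chi(t),Y\}$. By \eqref{eq:ito} with $P=1$, the conditional expectation $y$ of $Y(t)$ onto the present at time $t$ is a weak solution of $\partial_ty=Dy''-2\gamma\chi y$, with $y=1$ at time $s$. For $|E|<2$ this solution decays. Hence $\tau(Y(0))\to0$ as $s\to-\infty$, and the first term tends to zero in $\|\cdot\|_2$. \cqfd

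Let $U[\phi_1,\dots,\phi_{P-1}]:=\langle G\phi_1G\cdots\phi_{P-1}G\rangle$, which is a function of $x$ and $E$. At fixed $E$, set
\[
T_P(\phi_1,\dots,\phi_P):=\int_\T U[\phi_1,\dots,\phi_{P-1}]\,\phi_P\,dx .
\]
Then $\tau(f(H)G\phi_1\cdots G\phi_P)=\int fT_P\,\rho\,dE$. Since $f(H)$ is central and $\|G\|\leq1$, for almost every $E$ the form $T_P$ is cyclic and
\begin{equation}\label{eq:bound}
|T_P(\phi_1,\dots,\phi_P)|\leq\|\phi_j\|_{L^1}\prod_{l\neq j}\|\phi_l\|_\infty\qquad\text{for each }j .
\end{equation}
This holds first for a countable family of trigonometric polynomials, and it lets us extend $T_P$ to all bounded functions. We write $U_{ij}:=U[\phi_{i+1},\dots,\phi_{j-1}]$, and
\[
\mu:=2\gamma/D(E),\qquad\cH_\mu:=-\partial_x^2+\mu\chi .
\]

The trace $\tau(f(H)G(t)\phi_1(t)\cdots G(t)\phi_P(t))$ does not depend on $t$. We compute its right derivative at $t=0$ from \eqref{eq:Gdot} and from \eqref{eq:ito}, which applies thanks to Lemma \ref{lem:past}. As $f$ is arbitrary, we may fix $E$ and divide by $D(E)$. For $P=1$ we get $\cH_\mu\langle G\rangle=\mu\chi_+$. For $P\geq2$ we get the stationarity relations
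\begin{equation}\label{eq:stat}
\sum_jT_P(\dots,\cH_\mu\phi_j,\dots)=2\sum_{i<j}\int_\T\phi_i'\phi_j'\,U_{ij}U_{ji}\,dx+\mu\sum_jT_{P-1}(\dots,\phi_{j-1}\chi_+\phi_j,\dots).
\end{equation}
By \eqref{eq:bound} they extend to $\phi_j\in H^2(\T)$. Denote the right hand side by $\mathcal{J}_\mu(\phi_1,\dots,\phi_P)$, and let $\phi_{j,t}:=e^{-t\cH_\mu}\phi_j$. Evaluated on these functions, the left hand side is minus the time derivative of $T_P$. So, for bounded $\phi_j$,
\begin{equation}\label{eq:duhamel}
T_P(\phi_1,\dots,\phi_P)=\int_0^\infty\mathcal{J}_\mu(\phi_{1,t},\dots,\phi_{P,t})\,dt .
\end{equation}
Only loops with fewer than $P$ points enter $\mathcal{J}_\mu$. Thus $T_P=T_P^\mu$ is determined recursively by $\mu$.

\subsection{The local solution}

For ideal contacts, the test functions vanish at the ends of the conductor and the last term of \eqref{eq:stat} disappears. What remains is solved by the locality and exchange relations. Let $\cU_{ij}:=\cU[\phi_{i+1},\dots,\phi_{j-1}]$.

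\begin{proposition}\label{prop:local}
The form $\cT_P$ is cyclic. For $P\geq2$ and $\phi_j$ smooth on $[0,1]$ and vanishing at $0$ and $1$,
\begin{equation}\label{eq:ideal}
-\sum_j\cT_P(\dots,\phi_j'',\dots)=2\sum_{i<j}\int_0^1\phi_i'\phi_j'\,\cU_{ij}\,\cU_{ji}\,dx .
\end{equation}
\end{proposition}

{\it Proof.} Let $\cyc$ be the projection of formal series onto cyclic words. Consider
\[
F:=\sum_{P\geq1}\frac1P\int g_P(y_1,\dots,y_P)\cyc\big(a(y_1)\cdots a(y_P)\big)\,dy-\int_0^1\cyc\big(ab+\log(1-\Phi b)\big)\,dx .
\]
Since the $g_P$ are cyclic, the equations \eqref{eq:ab} say that $F$ is stationary in $a$ and $b$. Hence its variation with $\Phi$ is $\int\cyc(u\,\delta\Phi)\,dx$. The coefficient of $\se_1\cdots\se_P$ in $F$ is multilinear in the $\phi_j$, so it equals $\int\phi_j\,\cU_{jj}\,dx$ for every $j$. This is the cyclicity of $\cT_P$.

By locality, the second derivative of $g_P$ in its first variable consists only of the jumps \eqref{eq:exchange}. Inserting them in \eqref{eq:ab}, and using the boundary conditions, gives
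\begin{equation}\label{eq:ode}
b''+b'\,a\,b'=0,\qquad b(0)=0,\quad b(1)=1 .
\end{equation}
By induction on the degree, all coefficients of $a$ and $b$ are then smooth. Let $w:=(1-\Phi b)^{-1}$ and $\tilde w:=(1-b\Phi)^{-1}$. Differentiating $a=w\Phi$ and $u=bw$ gives
\[
a'=w\,\Phi'\,\tilde w+ab'a,\qquad u'=\tilde w\,b'\,w+u\Phi'u .
\]
Therefore
\[
\cyc\big(\Phi'u'-\Phi'u\Phi'u\big)=\cyc\big(\Phi'\tilde w\,b'w\big)=\cyc\big(a'b'-ab'ab'\big).
\]
As $a$ vanishes at both ends, the integral of the right hand side is $-\int\cyc\big(a(b''+b'ab')\big)dx$, which is zero by \eqref{eq:ode}. Integrating the left hand side by parts, with $u(0)=0$ and $u(1)=1$, we find
\[
\int_0^1\cyc\big(\Phi''u+\Phi'u\Phi'u\big)\,dx=\cyc\Phi'(1).
\]
For $P\geq2$, the coefficient of $\se_1\cdots\se_P$ in this identity is \eqref{eq:ideal}. \cqfd

Let $\phi_{j,t}$ now follow the heat flow on $[0,1]$ with Dirichlet conditions. Integrating \eqref{eq:ideal} along it gives, for bounded $\phi_j$ and $P\geq2$,
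\begin{equation}\label{eq:duhamel2}
\cT_P(\phi_1,\dots,\phi_P)=2\sum_{i<j}\int_0^\infty dt\int_0^1\phi_{i,t}'\,\phi_{j,t}'\;\cU_{ij}\,\cU_{ji}\,dx ,
\end{equation}
where $\cU_{ij}$ and $\cU_{ji}$ are evaluated on the $\phi_{l,t}$.

\subsection{Synthesis}

Comparing \eqref{eq:duhamel} with \eqref{eq:duhamel2} gives the following lemma, proved in Section \ref{sec:contact}.

\begin{lemma}\label{lem:contact}
Let $\mu\to\infty$ along a sequence, and let the forms $T_P^\mu$ be as above. For bounded $\phi_j$ supported in $[0,1]$, we have $T_P^\mu(\phi_1,\dots,\phi_P)\to\cT_P(\phi_1,\dots,\phi_P)$.
\end{lemma}

\begin{theorem}\label{th:steady}
Let $G$ solve \eqref{eq:lyap} with $(\nu_-,\nu_+)=(0,1)$, in one of the regimes (a), (b), (c). Let $f$ be bounded and continuous, and let $\phi_1,\dots,\phi_P$ be piecewise continuous and supported in $[0,1]$. For each $\gamma>0$, the trace $\tr(f(H)G\phi_1\cdots G\phi_P)$ converges in probability to a deterministic limit. As $\gamma\to\infty$, this limit tends to $\cT_P(\phi_1,\dots,\phi_P)\int f\rho\,dE$.
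\end{theorem}

{\it Proof.} In the ultraproduct, the trace equals $\int f\,T_P^{2\gamma/D(E)}\rho\,dE$. By \eqref{eq:duhamel}, this number does not depend on the realisation, the subsequence or the ultrafilter. This proves the convergence in probability. Along any sequence $\gamma\to\infty$, Lemma \ref{lem:contact} applies for almost every $E$. The bound \eqref{eq:bound} allows us to integrate over $E$. \cqfd

We return to general $\nu_\pm$. For a finite union of intervals $I\subset[0,1]$, let $G_I$ be the restriction of $G$ to the orbitals in $I$. The von Neumann entropy of that region is $\mathcal{S}_I=\Tr h(G_I)$, with $h(z):=-z\log z-(1-z)\log(1-z)$.

\begin{corollary}\label{cor:ent}
There is a measure $\varrho_I$ on $[0,1]$ with mass $|I|$ and moments $\cT_P(\mathbf{1}_I,\dots,\mathbf{1}_I)$. In the limit $L\to\infty$ followed by $\gamma\to\infty$, in probability,
\[
N^{-1}\mathcal{S}_I\ \longrightarrow\ \mathfrak{s}_I:=\int h\big(\nu_-+(\nu_+-\nu_-)z\big)\,\varrho_I(dz).
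\]
If $I$ lies to the left of $J$, the limiting mutual information per orbital satisfies
\[
\mathfrak{s}_I+\mathfrak{s}_J-\mathfrak{s}_{I\cup J}\ \geq\ 4(\nu_+-\nu_-)^2\int_Ix\,dx\int_J(1-y)\,dy .
\]
\end{corollary}

{\it Proof.} Theorem \ref{th:steady} with $f=1$ gives all moments of the spectral measure of $G_I$. This measure is supported in $[0,1]$, where $h$ is continuous, which proves the first claim. The function $h(z)+2z^2$ is concave, so its trace does not decrease when the off-diagonal blocks of $G_{I\cup J}$ are erased. This means that $\mathcal{S}_I+\mathcal{S}_J-\mathcal{S}_{I\cup J}\geq4\Tr(G\mathbf{1}_IG\mathbf{1}_J)$. We conclude with \eqref{eq:disjoint} and $g_2(x,y)=x(1-y)$ for $x<y$. \cqfd

\subsection{Examples}

For $P=1$ we recover the linear density profile. For $P=2$,
\[
\cT_2(\phi_1,\phi_2)=\int_0^1x^2\phi_1\phi_2\,dx+\iint\big(\min(x,y)-xy\big)\,\phi_1(x)\phi_2(y)\,dx\,dy .
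\]
For three test functions with disjoint supports placed from left to right, the kernel in \eqref{eq:disjoint} is $x_1(1-2x_2)(1-x_3)$. These are the orders tested numerically in \cite{HJ}. With four points, the kernel depends on the order in which the loop visits them. If $\phi_1,\dots,\phi_4$ have disjoint supports placed from left to right, the formulas of \cite{BJ} give the kernels
\begin{align*}
x_1(1-3x_2-2x_3+5x_2x_3)(1-x_4)&\qquad\text{for }\tr(G\phi_1G\phi_2G\phi_3G\phi_4),\\
x_1(1-4x_2-x_3+5x_2x_3)(1-x_4)&\qquad\text{for }\tr(G\phi_1G\phi_3G\phi_2G\phi_4).
\end{align*}

For the whole conductor, take the scalar $\Phi=1/z$, so that $a=1/(z-b)$. The solution of \eqref{eq:ode} is $z-b=z^{1-x}(z-1)^x$, and the Stieltjes transform of $\varrho_{[0,1]}$ is $\int_0^1(z-b)^{-1}dx$. The occupation numbers of the static conductor thus have the density
\[
\frac{1}{z(1-z)\big(\pi^2+\log^2\frac{1-z}{z}\big)},\qquad0<z<1,
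\]
found for Q-SSEP in \cite{BH1}.

\section{Appendix}\label{sec:app}

\subsection{The Gaussian estimate}\label{sec:gauss}

We prove \eqref{eq:dyson} and the variance bound. For orbitals $p$ and $q$, let $\cR^{pq}$ be the corresponding $k\times k$ block of $\cR$. Gaussian integration by parts in $(H-Z)\cR=1$ gives
\begin{equation}\label{eq:ibp}
1+\E\big[(Z+S\mathfrak{m})\,\mathfrak{m}\big](\alpha)=-\frac{\theta}{n^2}\sum_\beta S_{\alpha\beta}\sum_{p\in\alpha,\,q\in\beta}\E\big[\cR^{qp}\cR^{qp}\big].
\end{equation}
By \eqref{eq:chain}, $\|\cR\|\leq C/\eta$. Moreover $\cR_{ij}$ is the product of $\cR_{ii}$ with a bounded operator on its right, and also of $\cR_{jj}$ with a bounded operator on its left. The resolvent identity gives $\cR_{jj}\cR_{jj}^*=\cR_{jj}^*\cR_{jj}\leq C\eta^{-1}|\mathrm{Im}\,\cR_{jj}|$, and $\mathrm{Im}\,\cR_{jj}$ has a fixed sign. Hence, in Hilbert-Schmidt norm,
\[
\E\|\Pi_\alpha\cR\|_{HS}^2+\E\|\cR\,\Pi_\alpha\|_{HS}^2\leq Cn\,\eta^{-1}\bar m .
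\]
So the right hand side of \eqref{eq:ibp} is at most $Cn^{-1}\eta^{-1}\bar m$.

The gradient of $\mathfrak{m}_{ij}(\alpha)$ with respect to $H$ is $-n^{-1}\sum_l\cR_{lj}\Pi_\alpha\cR_{il}$. The entries of $H$ have variances at most $2/n$, so the Gaussian Poincar\'e inequality gives
\[
\mathrm{Var}\,\mathfrak{m}_{ij}(\alpha)\leq Cn^{-3}\eta^{-2}\,\E\|\Pi_\alpha\cR\|_{HS}^2\leq Cn^{-2}\eta^{-3}\bar m .
\]
This also bounds the error made by factorising the expectation on the left of \eqref{eq:ibp}. In regime (a) we have $n\eta^2\to\infty$, so both errors are $o(\eta)\bar m$. This is the first relation in \eqref{eq:dyson}. The second follows in the same way from $\cR(H-Z)=1$.

\subsection{The limit of ideal contacts}\label{sec:contact}

We prove Lemma \ref{lem:contact} through a stronger statement, by induction on $P$.

\medskip\noindent
{\it Let $\phi_1^\mu,\dots,\phi_P^\mu$ be uniformly bounded on $\T$. Suppose that they converge to functions $\phi_j$ supported in $[0,1]$, strongly in $L^2$ for $j<P$ and weakly for $j=P$. Then $T_P^\mu(\phi_1^\mu,\dots,\phi_P^\mu)\to\cT_P(\phi_1,\dots,\phi_P)$.}

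\medskip
This statement implies that $U^\mu[\phi_1^\mu,\dots,\phi_{P-1}^\mu]\to\cU[\phi_1,\dots,\phi_{P-1}]$ strongly in $L^2(0,1)$. Indeed, a fixed $\phi_P$ gives weak convergence, and we may then take for $\phi_P^\mu$ the complex conjugate of the difference, restricted to $[0,1]$.

For $P=1$, the function $\langle G\rangle$ minimises $\int_\T|y'|^2+\mu\chi_-|y|^2+\mu\chi_+|1-y|^2$. It converges in $L^2(\T)$ to the continuous function equal to $0$ and $1$ on the two reservoirs and affine in between. This limit is $x$ on $[0,1]$, as required.

Let $P\geq2$, and let $\mathcal{E}_\mu(\phi):=\int_\T|\phi'|^2+\mu\chi|\phi|^2$. By monotone convergence of forms \cite{Simon}, $(1+\cH_\mu)^{-1}$ decreases strongly to the resolvent of the Dirichlet Laplacian on the complement of the reservoirs, extended by zero. These operators are dominated by the compact operator $(1-\partial_x^2)^{-1}$, so the convergence holds in norm. Therefore, for $t>0$, both $e^{-t\cH_\mu}$ and $\cH_\mu e^{-2t\cH_\mu}$ converge in norm to compact operators.

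It follows that, for every $j$ including $j=P$, the function $\phi_{j,t}^\mu:=e^{-t\cH_\mu}\phi_j^\mu$ converges in $L^2$ to the Dirichlet flow $\phi_{j,t}$, and that $\mathcal{E}_\mu(\phi_{j,t}^\mu)\to\int|\phi_{j,t}'|^2$. By weak lower semicontinuity, the derivatives then converge strongly in $L^2(\T)$, and $\mu\int\chi|\phi_{j,t}^\mu|^2\to0$. The $\phi_{j,t}^\mu$ are uniformly bounded by the maximum principle. By \eqref{eq:bound}, the last term of \eqref{eq:stat} tends to zero. By the induction hypothesis, the other terms of $\mathcal{J}_\mu$ converge to the integrand of \eqref{eq:duhamel2}, for each $t>0$.

It remains to justify the integration over $t$. By \eqref{eq:bound},
\[
|\mathcal{J}_\mu(\phi_{1,t}^\mu,\dots,\phi_{P,t}^\mu)|\leq C\sum_{i<j}\mathcal{E}_\mu(\phi_{i,t}^\mu)^{1/2}\,\mathcal{E}_\mu(\phi_{j,t}^\mu)^{1/2}.
\]
On an interval $[\varepsilon,1/\varepsilon]$ this is bounded uniformly in $\mu$, and dominated convergence applies. Outside it we use the Cauchy-Schwarz inequality and
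\[
2\int_{t_1}^{t_2}\mathcal{E}_\mu(\phi_{j,t}^\mu)\,dt=\|\phi_{j,t_1}^\mu\|_{L^2}^2-\|\phi_{j,t_2}^\mu\|_{L^2}^2 .
\]
The integral over all times is bounded for every $j$. In each pair $i<j$ we have $i<P$, so $\phi_i^\mu$ converges strongly. Its integral outside $[\varepsilon,1/\varepsilon]$ therefore converges to
\[
\tfrac12\big(\|\phi_i\|_{L^2}^2-\|\phi_{i,\varepsilon}\|_{L^2}^2+\|\phi_{i,1/\varepsilon}\|_{L^2}^2\big),
\]
which tends to zero with $\varepsilon$. Thus \eqref{eq:duhamel} converges to \eqref{eq:duhamel2}, and the induction is complete. \cqfd

\end{document}
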